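\documentclass[reqno,10pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{propos}[thm]{Proposition}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\F{{\cal F}}
\def\one{{\bf 1}}
\def\dir{\mathop{\rm dir}}
\def\Var{\mathop{\rm Var}}
\def\Ent{\mathop{\rm Ent}}
\def\eps{\varepsilon}
\def\ph{\varphi}
\def\si{\sigma}
\def\la{\lambda}
\def\QED{\hfill$\square$\vskip 3mm}

\begin{document}

\title{\Large THE CRITICAL DIMENSION FOR THE UNIQUENESS\\
OF AN INFINITE ORIENTED CLUSTER}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider oriented percolation in $d+1$ dimensions in which $d$ directions are always open.
Wu and Zhang showed that any two infinite oriented clusters of the square lattice differ in only
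finitely many vertices. We prove a three-dimensional version of their theorem. In the
Rajesh--Dhar model on $\Z^3$, and in its Poisson limit, any two clusters agree outside a bounded
set in every cone interior to the octant. This happens only barely, since the radius beyond
which they agree has no finite positive moment. In four and more dimensions the Poisson model
has infinitely many inequivalent clusters. Its infinite cluster is therefore unique if and only
if the dimension is at most three.
\end{abstract}

\section{Introduction and statement of the results.}

A {\em site} is a pair $(x,k)\in\R^d\times\Z$, with {\em position} $x$ and {\em level} $k$.
Positions are ordered coordinatewise. Let $\Pi_k$, $k\in\Z$, be independent and identically
distributed random subsets of $\R^d$. For each $q\in\Pi_k$ we place an open {\em bond} from
$(q,k)$ to $(q,k+1)$. An {\em open path} may go straight from $(x,k)$ to $(y,k)$ whenever
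$x\le y$, and may go up along open bonds. We work with two choices of $\Pi_k$.

In the {\em lattice model}, $\Pi_k$ contains each point of $\Z^d$ independently with probability
$p\in(0,1)$. On the integer sites this is oriented bond percolation on $\Z^{d+1}$ with parameters
$(1,\dots,1,p)$. It was introduced by Domany and Kinzel \cite{DK} for $d=1$ and by Rajesh and
Dhar \cite{RD} for $d=2$. In the {\em Poisson model}, $\Pi_k$ is a Poisson process of intensity
one. This is the limit of the rescaled lattice model as $p\to0$.

Let $C_u$ be the set of sites that can be reached from $u$ by open paths. For $u=(w,b)$,
$$C_u=\{(x,k):\ x\ge w,\ b\le k\le G_u(x)\},$$
where $G_u(x)$ is the {\em height} of the cluster at $x$. We abbreviate $C_{(0,b)}$ and
$G_{(0,b)}$ to $C_b$ and $G_b$.

Oriented clusters with different roots are never equal, so the uniqueness theorem of Aizenman,
Kesten and Newman \cite{AKN} has no literal analogue. For the usual supercritical model,
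Grimmett and Hiemer \cite{GH} proved that infinite clusters intersect. Wu and Zhang \cite{WZ}
proposed a much stronger notion, that two infinite clusters have a finite symmetric difference,
and established it on the square lattice. There the boundary of a cluster consists of two paths,
and such paths coalesce like random walks. Sarkar and Sun \cite{SS} later showed that they
converge to the Brownian web. Swart \cite[Section 1.5]{Sw} pointed out that the strong form of
uniqueness was known only in one space dimension. In higher dimensions the boundaries are
surfaces, and uniqueness requires two of them to merge in all directions at once.

In our models a cluster contains a whole orthant at its lowest level. Distinct clusters
therefore always differ near the boundary of the positive orthant of $\R^{d+1}$, and we must
discard this trivial difference. An {\em interior cone} is a closed cone ${\cal K}$ with
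${\cal K}\setminus\{0\}\subset(0,\infty)^{d+1}$. We write
$$C_u\asymp C_v\quad\mbox{if $(C_u\,\Delta\,C_v)\cap{\cal K}$ is bounded for every interior cone
${\cal K}$.}$$
In the model of \cite{WZ} with $p<1$, each cluster lies in an interior cone apart from finitely
many vertices, so this is the relation used there. Our first result is that uniqueness persists
in three dimensions.

\begin{thm}\label{t1}
Consider the lattice model with $d=2$ and any $p\in(0,1)$, or the Poisson model with $d\le2$.
Almost surely, $C_u\asymp C_v$ for all sites $u$ and $v$.
\end{thm}

In every higher dimension the opposite holds.

\begin{thm}\label{t2}
Consider the Poisson model with $d\ge3$, and let $\Gamma\subset(0,\infty)^d$ be a nonempty open
cone. Then
\begin{description}
\item[\hskip 8mm{\it (i)}] the set $\{x\in\Gamma:G_1(x)>G_0(x)\}$ is unbounded with positive
probability, and
\item[\hskip 8mm{\it (ii)}] almost surely, the clusters $C_b$, $b\in\Z$, fall into infinitely
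many classes under $\asymp$.
\end{description}
\end{thm}

\begin{corol}
In the Poisson model, the infinite oriented cluster is unique under $\asymp$ if and only if the
dimension $d+1$ is at most three.
\end{corol}

Dimension three is itself critical. For $x\in\R^d$ let $t(x)=(x_1+\dots+x_d)/d$ be its
{\em time} and $\dir x=x/t(x)$ its {\em direction}.

\begin{thm}\label{t3}
Consider either model with $d=2$. Let $\Theta$ be a nondegenerate compact interval of directions
with positive coordinates, and let $R=\sup\{t(x):\dir x\in\Theta,\ G_1(x)>G_0(x)\}$. Then
$R<\infty$ almost surely, but $\P(R\ge n)=n^{-o(1)}$.
\end{thm}

A heuristic count explains these results. Let $\chi$ and $\xi$ be the exponents for the height
fluctuations and for the wandering of paths. The gap $G_1-G_0$ has mean one, and at time $n$ it
should be of order $n^\chi$ where it is positive. There are about $n^{(1-\xi)(d-1)}$ essentially
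different directions, so about $n^{(1-\xi)(d-1)-\chi}$ of them carry a gap. For $d=2$ the
Kardar--Parisi--Zhang (KPZ) values $\chi=1/3$ and $\xi=2/3$ make this exponent zero, and the gaps
die out like a critical branching process. For $d=3$, with $\xi=(1+\chi)/2$, the exponent is
positive exactly when $\chi<1/2$.

A single height $G_b$ has the law of a last-passage time, which is exactly solvable for $d=2$.
Two heights, however, use independent bonds wherever they differ. Dauvergne and Zhang \cite{DZ}
singled out this kind of coupling as one that they expect not to be governed by the directed
landscape. We control it by the van den Berg--Kesten (BK) inequality for $d=2$, and by a second
moment for $d\ge3$. When $d=3$ the square-root bound of Bollob\'as and Brightwell \cite{BB} on
longest chains just fails to suffice. Polynomial improvements of such bounds were recently
obtained for rotationally invariant first-passage percolation by Basu, Sidoravicius and Sly
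\cite{BSS2} and by Armstrong and Bou-Rabee \cite{AB}. We prove the version for chains that we
need in Section 5.

Our proofs use the curvature of the limit shape and, for $d=2$, the sharp KPZ estimates. We do
not settle the question for the lattice model with $d\ge3$, or for lattice models in which every
direction has closed edges.

\section{Last-passage times, slab estimates and straightness.}

From now on $d\ge2$ unless we say otherwise, and $d=2$ in the lattice model. Let
$\one=(1,\dots,1)$ and $V=\{t=0\}$. The letter $\Theta$ denotes a compact set of directions with
positive coordinates. Constants $c,C>0$ may depend on $d$, $p$ and $\Theta$. Let $\F_n$ be
generated by the bonds with time at most $n$. We use the norm
$$\|Y\|=\inf\{r>0:\E e^{|Y|/r}\le2\}.$$
Thus $\P(|Y|>r\|Y\|)\le2e^{-r}$, and taking the maximum of $m$ variables costs at most a factor
$C\log(1+m)$ in norm. We translate the lattice by an irrational multiple of $\one$ lying in
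$(0,1)^2$. This affects none of the theorems, and no bond then has a rational time.

An {\em environment} is a collection of weights on $\R^d$. In the Poisson model these are unit
weights at the points of a Poisson process of intensity one. In the lattice model they are
independent weights at the lattice points, equal to $j\ge0$ with probability $(1-p)p^j$. For
$x\le y$, let $L(x,y)$ be the largest weight of a chain between $x$ and $y$. A {\em geodesic} is
the polygon from $x$ to $y$ through an optimal chain. We always choose the arguments of $L$ to
carry no weight. Then $L(x,z)\ge L(x,y)+L(y,z)$, with equality if $y$ is on a geodesic from $x$
to $z$.

For a set $S$ of sites, let $G_S=\max_{u\in S}G_u$. A path cannot overtake $G_S$ without meeting
it, so
\begin{equation}\label{mono}
k\le G_S(y)\quad\mbox{implies}\quad G_{(y,k)}\le G_S .
\end{equation}
In particular $G_b$ is nondecreasing in $b$.

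\begin{lemma}\label{law}
Let $S$ be a fixed bounded set of sites with a common rational time. There is an environment,
with the law described above, in which
$$G_S(x)=\max\{k+L(y,x):(y,k)\in S,\ y\le x\}.$$
Its relevant weights up to time $n$ are $\F_n$-measurable. If $S=\{(0,b)\}$, each geodesic from
$0$ to $x$ is the projection of an open path from $(0,b)$ to $(x,G_b(x))$.
\end{lemma}

{\bf Proof.} Let $G_S(q-)$ be the height at $q$ when the bonds at $q$ are ignored. If it is
finite, give $q$ as its weight the number of consecutive open bonds at $q$ starting from level
$G_S(q-)$. Reveal the bonds in the order of time. Then $G_S(q-)$ is known before the bonds at
$q$ are seen, and all levels have the same law. Hence the weights have the required law. (In the
Poisson case they form a simple point process whose compensator is Lebesgue measure.) The
identity $G_S(q)=G_S(q-)+\mbox{weight}(q)$ is the recursion satisfied by the displayed maximum.
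Following it along a geodesic gives the open path. \QED

Both models are invariant under a point reflection combined with the reversal of all paths. So
Lemma \ref{law}, and Lemma \ref{slab} below, have {\em mirror} versions in which time runs
backwards.

The growth rate of $L(0,w)$ is
$$g(w)=\mu(w_1\cdots w_d)^{1/d}\qquad\mbox{or}\qquad
g(w)=\frac{p(w_1+w_2)+2\sqrt{pw_1w_2}}{1-p}$$
in the Poisson model \cite{BW} and the lattice model \cite{J}, respectively. Here
$\mu=\mu(d)\in(0,\infty)$. For $e\in\Theta$ put
$$\la_e(w)=\nabla g(e)\cdot w,\qquad |w|_e=|w-t(w)e|,\qquad X_e(x,y)=L(x,y)-\la_e(y-x).$$
The formulas for $g$ show that
\begin{equation}\label{curv}
c|w|_e^2/t(w)\le\la_e(w)-g(w)\le C|w|_e^2/t(w)\qquad\mbox{for all }w\ge0,\ w\ne0.
\end{equation}
A nondecreasing function $N\ge1$ is a {\em fluctuation bound} if, for every $\Theta$,
$$\|L(x,y)-g(y-x)\|\le CN(t(y-x))\qquad\mbox{whenever }\dir(y-x)\in\Theta.$$
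In that case, for $e\in\Theta$ and all $x\le y$, with $t=t(y-x)>0$,
\begin{equation}\label{two}
-Y-C|y-x|_e^2/t\le X_e(x,y)\le Y-c|y-x|_e^2/t,\qquad\mbox{where }\|Y\|\le CN(2t).
\end{equation}
This is clear from (\ref{curv}) if $\dir(y-x)$ lies in a compact neighborhood of $\Theta$.
Otherwise the lower bound holds because $L\ge0$, and the upper bound follows on replacing $y$ by
$y+\eps t\one$ with a small fixed $\eps$.

We use the following known facts about the plane.

\begin{propos}\label{kpz}
Let $d=2$. In both models, $(1+t)^{1/3}$ is a fluctuation bound. Moreover, let $A>0$,
$\dir(y-x)\in\Theta$, and let $t=t(y-x)$ be large. Then $L(x,y)-g(y-x)$ exceeds $At^{1/3}$ with
probability at least $c(A)>0$, and is less than $-At^{1/3}$ with probability at least $c(A)$.
\end{propos}

For the Poisson model, the tail bounds are in \cite{BDJ,Se} and the Tracy--Widom limit is in
\cite{BDJ}. For the lattice model, the upper tail is in \cite{J} and the lower tail is in
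\cite{BDMMZ}. The Tracy--Widom limit of \cite{J} holds along any sequence of directions in
$\Theta$ by \cite{DNV}. The second assertion follows because the limit law has full support. The
next proposition is proved in Section 5.

\begin{propos}\label{gain}
In the Poisson model with $d\ge2$, there is $a\in[1/3,1/2)$ such that $(1+t)^a$ is a fluctuation
bound.
\end{propos}

Given a fluctuation bound $N$, we call a pair $(s,\si)$ {\em admissible} if $\si/s$ is less than
a sufficiently small constant and
$$N(r)\le\si\max\{(r/s)^{1/3},r/s\}\qquad\mbox{for all }r\ge1.$$
For $N(t)=(1+t)^a$ with $1/3\le a<1$, the pair $(s,2s^a)$ is admissible when $s$ is large. Put
$\ell=\sqrt{s\si}$, and tile $V$ by cubes of diameter $\ell$, called {\em cells}. A position $x$
is {\em over} the cell $Q$ if $x-t(x)e\in Q$. A {\em slab} of length $s$ is a set
$\{t_0\le t\le t_0+s\}$. The chaining argument below follows \cite{BSS1}.

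\begin{lemma}\label{slab}
Let $(s,\si)$ be admissible and $e\in\Theta$.
\begin{description}
\item[\hskip 8mm{\it (i)}] For fixed $u$, the supremum of $(-X_e(u,x))_+$ over all $x$ with
$s/4\le t(x-u)\le4s$ and $|x-u|_e\le10\ell$ has norm at most $C\si$.
\item[\hskip 8mm{\it (ii)}] For each slab of length $s$ and each cell $Q$ there is $W\ge0$,
determined by the weights in the slab, such that $\|W\|\le C\si$ and, for all $x\le y$ in the
slab with $x$ over $Q$,
\begin{equation}\label{up}
X_e(x,y)\le W-c|y-x|_e^2/s .
\end{equation}
\item[\hskip 8mm{\it (iii)}] If $e=\one$, we may also require, for those pairs with $t(y-x)=s$
and $|y-x|_e\le s/8$, that
\begin{equation}\label{both}
|L(x,y)-g(y-x)|\le W+\si\log^2(2+|y-x|_e/\ell).
\end{equation}
\end{description}
\end{lemma}

{\bf Proof.} (i) For $1\le j\le\log_2s$ take a grid of mesh $2^{-j}s/100$ along $e$ and
$2^{-j}\ell$ along $V$. Let $x_0=u$, and obtain $x_j$ by rounding $x-2^{-j}(x-u)$ to this grid.
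The step $x_{j+1}-x_j$ has time of order $2^{-j}s$, and $|x_{j+1}-x_j|_e\le C2^{-j}\ell$. In
particular it is positive. As $x$ varies there are at most $C2^{2dj}$ pairs $(x_j,x_{j+1})$. By
(\ref{two}), the largest loss $(-X_e(x_j,x_{j+1}))_+$ among them has norm at most
$C(j+1)2^{-j/3}\si$. The final step to $x$ loses at most $C$. Now sum over $j$.

(ii) Suppose $y$ is over a cell $Q'$ whose center is at distance $j\ell$ from that of $Q$. Take
$u$ over the center of $Q$ at time $s$ before the slab, and $v$ over the center of $Q'$ at time
$s$ after it. Then
\begin{equation}\label{ext}
X_e(x,y)\le X_e(u,v)-X_e(u,x)-X_e(y,v).
\end{equation}
By (\ref{two}), part (i) and its mirror, the right side is at most $Y_{Q'}-cj^2\si$ with
$\|Y_{Q'}\|\le C\si$. Half of the quadratic term pays for the union bound over $Q'$. Let $W$ be
the least nonnegative number for which (\ref{up}) holds.

(iii) Draw the line through the center of $Q$ on the first face of the slab and the center of
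$Q'$ on the second. Let $e'$ be its direction. Take $u,v$ on this line at the same times as in
(ii), and let $m$ be their midpoint. Use (\ref{ext}) for $e'$, together with
$X_{e'}(x,y)\ge X_{e'}(x,m)+X_{e'}(m,y)$. This bounds $|X_{e'}(x,y)|$, uniformly over the two
cells, by a variable of norm at most $C\si$. Also $0\le(\la_{e'}-g)(y-x)\le C\si$. The logarithmic
term pays for the union bound over $Q'$, since $\sum_{Q'}e^{-c\log^2(2+j)}<\infty$. \QED

The next lemma is Newman's straightness argument \cite{N}.

\begin{lemma}\label{straight}
Suppose $(1+t)^a$ is a fluctuation bound, $1/3\le a<\alpha<1$, and $\zeta=(1-\alpha)/2$. There
are events $B_\rho$, $\rho=1,2,4,\dots$, determined by the weights up to time $2\rho$, with
$\P(B_\rho)\le C\exp(-\rho^c)$ and the following property. Let $\rho$ be large and
$\dir x\in\Theta$, and suppose that no $B_{\rho'}$ with $\rho\le\rho'<t(x)$ occurs. Then every
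$y$ with $t(y)\ge\rho$ on a geodesic from $0$ to $x$ satisfies
$|\dir y-\dir x|\le C\rho^{-\zeta}$.
\end{lemma}

{\bf Proof.} Let $\Theta'$ be a compact neighborhood of $\Theta$. Let $B_\rho$ be the event that,
for some $0\le y\le x$ with $\rho\le t(y)\le t(x)\le2\rho$ and $e=\dir x\in\Theta'$, one of
$$X_e(0,x)\ge-\rho^\alpha,\qquad X_e(y,x)\le\rho^\alpha,\qquad
X_e(0,y)\le\rho^\alpha-c|y|_e^2/\rho$$
fails. Lemma \ref{slab}, with a union bound over the cells and over a $\rho^{-1}$-net of
directions, bounds $\P(B_\rho)$. Off $B_\rho$, if $y$ is on a geodesic to $x$, then
$c|y|_e^2/\rho\le3\rho^\alpha$, so $|\dir y-\dir x|\le C\rho^{-\zeta}$. Apply this on successive
dyadic scales, going down from the endpoint. The errors form a geometric series, so the
directions stay in $\Theta'$. \QED

\section{Proof of Theorem \ref{t1}.}

In this section $d=2$ and $\Theta$ is an interval. Let $n$ be a large integer and
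$\si=\lceil n^{1/3}\rceil$. Choose consecutive directions $e_j\in\Theta$ at spacing $n^{-1/3}$
so that the {\em windows}
$$I_j=\{x:\ t(x)=n,\ |x-ne_j|\le n^{2/3}\}$$
cover $n\Theta$. There are at most $C\si$ windows. We write $\la_j$ and $X_j$ for $\la_{e_j}$ and
$X_{e_j}$.

We first show that the heights $G_0,\dots,G_\si$ reduce to a bounded number of distinct functions
on each window. Bounding disjoint near-optimal paths by the BK inequality is familiar from
\cite{BHS}.

\begin{lemma}\label{count}
Let $\nu_j$ be the number of $b\in\{1,\dots,\si\}$ such that $G_b>G_{b-1}$ somewhere on $I_j$.
Then $\E\nu_j^2\le C$.
\end{lemma}

{\bf Proof.} We drop the index $j$. For each $b$ counted by $\nu$, choose $x\in I$ with
$G_b(x)>G_{b-1}(x)$, and an open path $\pi_b$ from $(0,b)$ to $(x,G_b(x))$. This path lies in
$C_b$ and cannot meet $C_{b-1}$. So each of its sites $(y,k)$ satisfies
$G_{b-1}(y)<k\le G_b(y)$. Hence {\em the paths $\pi_b$ are pairwise disjoint}.

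Call $k-\la(y)$ the {\em lead} of the site $(y,k)$. For an integer $T\ge1$, let ${\cal G}_T$ be
the event that
\begin{enumerate}
\item $G_0\ge\la-T\si$ on $I$;
\item $G_\si(y)\le\la(y)+T\si-c|y|_e^2/n$ for $y\ge0$ with $t(y)\le n$;
\item no open path goes from a site with time in $[0,n]$ and lead less than $-2T\si$ to a site
with position in $I$ and lead at least $-T\si$.
\end{enumerate}
Lemmas \ref{law} and \ref{slab} give $\P({\cal G}_T^c)\le Ce^{-cT}$. For the third condition we
use their mirror versions. On ${\cal G}_T$, the paths $\pi_b$ have leads in $[-2T\si,T\si]$ and
positions with $|y|_e\le C\sqrt T\,n^{2/3}$. From start to end, the lead of each of them drops by
at most $2T\si$.

Suppose $T\le n^{1/10}$. Cut the times $[0,n]$ into $m=\lceil(16T)^{3/2}\rceil$ slabs of length
$s=n/m$. On ${\cal G}_T$, each $\pi_b$ crosses some slab with a drop of at most
$2T\si/m\le s^{1/3}/4$. Cut the faces of the slabs into intervals of length $(\eta s)^{2/3}$,
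where $\eta$ is a small constant. For intervals $J,J'$ on the two faces of a slab, and a multiple
$h$ of $s^{1/3}/4$, let $A(J,J',h)$ be the following increasing event. Some open path starts at a
position in $J$ with lead in $(h-s^{1/3}/4,h]$, and ends at a position in $J'$ with lead at least
$h-s^{1/3}/2$. On ${\cal G}_T$, each $\pi_b$ witnesses one of a fixed family of at most $CT^C$
such events.

We claim that each event $A$ of this family has probability at most $1-c$, with $c$ independent
of $T$. By (\ref{mono}) and Lemma \ref{law},
$$\P(A)\le\P\Big(\max_{x\in J,\,y\in J'}X(x,y)\ge-s^{1/3}/2\Big).$$
Let $u$ be the center of $J$ minus $\eta se$, and let $v$ be the center of $J'$ plus $\eta se$.
By (\ref{ext}) and Lemma \ref{slab} (i) at scale $\eta s$, the maximum is at most $X(u,v)+Y$ with
$\|Y\|\le C(\eta s)^{1/3}$. Since $\sqrt T\,n^{2/3}=o(s)$, the direction of $v-u$ is close to
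$e$. Since $\la\ge g$, Proposition \ref{kpz} shows that $X(u,v)<-s^{1/3}$ with probability
bounded below. The claim follows when $\eta$ is small.

By the BK inequality \cite{BK,vdB}, $A$ occurs disjointly $i$ times with probability at most
$(1-c)^i$. Therefore $\E[\nu^4;{\cal G}_T]\le CT^C$. Decompose according to the first $T$ for
which ${\cal G}_T$ occurs, and use the Cauchy--Schwarz inequality and $\nu\le\si$. We get
$$\E\nu^2\le\sum_{T\le n^{1/10}}CT^Ce^{-cT}+C\si^2\exp(-cn^{1/10})\le C.$$
\QED

Let ${\cal J}$ be the set of $j$ such that $G_1>G_0$ somewhere on $I_j$. Let $T_j$ be the least
$T\ge1$ such that
$$G_1\le\la_j+T\si\ \mbox{ on }I_j,\qquad
G_0(ne_l)\ge g(ne_l)-T(1+|l-j|)\si\ \mbox{ for all }l.$$
Define $T_j^*$ in the same way with $G_\si$ in place of $G_1$ and $G_0-\si$ in place of $G_0$.
Lemmas \ref{law} and \ref{slab} give $\|T_j^*\|\le C$. For $1\le b\le\si$, the pair
$(G_{b-1}-b+1,\,G_b-b+1)$ has the law of $(G_0,G_1)$, and its value of $T_j$ is at most $T_j^*$.
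Summing over $b$ gives $\si\E[T_j;\,j\in{\cal J}]\le\E[\nu_jT_j^*]\le C$. As there are at most
$C\si$ windows,
\begin{equation}\label{tight}
\E\sum_{j\in{\cal J}}T_j\le C.
\end{equation}
This is the point at which we use $\chi+\xi=1$. Next we show that a bounded number of gaps can all
be closed at once.

\begin{lemma}\label{kill}
Let ${\cal E}_n$ be the event that no open path in $C_1\setminus C_0$ goes from a position in
$\bigcup_jI_j$ to a position in $\bigcup_l2I_l$. For every $M$ there is $c(M)>0$ such that, for
large $n$,
$$\P({\cal E}_n\mid\F_n)\ge c(M)\quad\mbox{on the event }\Big\{\sum_{j\in{\cal J}}T_j\le M\Big\}.$$
\end{lemma}

{\bf Proof.} The cluster $C_0$ is found without examining any bond that starts above $G_0$. Keep
those of these bonds that have time greater than $n$, and resample all other bonds. The result is
a configuration with the original law, independent of $\F_n$ and $C_0$. In it, let $H$ be the
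height grown from the sites $(x,G_1(x))$ with $x\in I_j$, $j\in{\cal J}$. A path as in the
definition of ${\cal E}_n$ uses only bonds that we kept. So ${\cal E}_n$ occurs if $H\le G_0$ on
every $2I_l$. Given $\F_n$, the heights $H$ and $G_0$ are independent, and Lemma \ref{law} applies
to each of them from time $n$.

We may assume ${\cal J}\ne\emptyset$. Let $h_l$ be the distance from $l$ to ${\cal J}$. Since
$|{\cal J}|\le M$, it takes each value at most $2M$ times. By (\ref{curv}),
$\la_j-\la_l\le(C-c|j-l|^2)\si$ on $I_j$. The mirror of (\ref{up}) therefore gives
$$H-\la_l\le(M+C-ch_l^2)\si+W_l\ \mbox{ on }2I_l,\qquad\|W_l\|\le C\si .$$
For a suitable $M'=M'(M)$, with probability at least $1/2$ we have $W_l\le(M'+h_l)\si$ for all
$l$. On the other hand, in the environment of $G_0$,
$$G_0(x)-\la_l(x)\ge-M(1+h_l)\si+X_l(ne_l,x)\qquad\mbox{for }x\in2I_l.$$
So, for a suitable $M''=M''(M)$, it is enough to bound below the probability that all the events
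$$A_l=\{X_l(ne_l,x)\ge(M''-ch_l^2/2)\si\mbox{ for all }x\in2I_l\}$$
occur. By Lemma \ref{slab} (i), $\P(A_l^c)\le2\exp(-c'h_l^2)$ once $h_l$ exceeds a constant
depending on $M$. Also every $\P(A_l)$ is bounded below in terms of $M$. To see this, pass through
$\frac32ne_l$, and apply Proposition \ref{kpz} to the first half and Lemma \ref{slab} (i) to the
independent second half. The events $A_l$ are increasing, so the FKG inequality gives
$\P(\bigcap_lA_l)\ge\prod_l\P(A_l)\ge c(M)$. \QED

{\it Proof of Theorem \ref{t1}.} If $d=1$, the difference of two heights is a symmetric simple
random walk until it reaches zero, where it stays. So let $d=2$.

By (\ref{tight}), with probability at least $1-C/M$ the condition in Lemma \ref{kill} holds for
infinitely many $n$. For each $m$, L\'evy's zero--one law says that
$\P(\bigcup_{i\ge m}{\cal E}_i\mid\F_n)$ converges to the indicator of this union. By Lemma
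\ref{kill}, the limit is positive with probability at least $1-C/M$. Letting $M\to\infty$, we find
that almost surely ${\cal E}_n$ occurs infinitely often.

Let $\Theta_0$ be a compact subset of the interior of $\Theta$. By Lemma \ref{straight} and the
Borel--Cantelli lemma, the following holds for all large $n$. If $\dir x\in\Theta_0$ and
$t(x)\ge2n$, a geodesic of $G_1$ to $x$ meets $\bigcup_jI_j$ and $\bigcup_l2I_l$. If
$G_1(x)>G_0(x)$, its open path lies in $C_1\setminus C_0$, which ${\cal E}_n$ forbids. Thus
$G_1=G_0$ at all distant points with direction in $\Theta_0$. By invariance under shifts of the
levels, the same is true of any two heights $G_b$ and $G_{b'}$.

Now let $u=(w,b)$ with $0\le w\le i\one$, where $i$ is an integer. By (\ref{mono}), $G_u\le G_b$.
For each $b'$, let $\rho(b')$ be the least integer time $\rho$ such that every geodesic of
$G_{b'}$ to a later point with direction in $\Theta_0$ is at a position $\ge i\one$ at time
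$\rho$. It is finite by Lemma \ref{straight}. Let $b'+K(b')$ be the maximum of $G_{b'}$ at that
time. The law of $K(b')$ does not depend on $b'$. Letting $b'\to-\infty$, we see that almost
surely $b'+K(b')\le b$ for some $b'$. By (\ref{mono}), $G_{b'}\le G_u\le G_b$ at all distant points
with direction in $\Theta_0$. Hence $G_u=G_0$ at all sufficiently distant such points.

Any two sites are of this form after the origin is moved by an integer vector, and countably many
sets $\Theta_0$ exhaust the directions. Far out in an interior cone, a site $(x,k)$ belongs to
$C_u$ exactly when $k\le G_u(x)$. The theorem follows. \QED

\section{Proof of Theorems \ref{t2} and \ref{t3}.}

Suppose $(1+t)^a$ is a fluctuation bound, and take $\alpha$ and $\zeta$ as in Lemma
\ref{straight}. Let $\Theta$ be a small closed ball of directions, so that the concentric ball
$\Theta'$ of twice the radius also has positive coordinates. For $n$ a power of two, put
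$$\Delta(\theta)=G_1(n\theta)-G_0(n\theta),\qquad Z_n=\int_\Theta\Delta(\theta)\,d\theta,$$
where $d\theta$ is the uniform probability measure. Since $G_1-1$ has the law of $G_0$, we have
$\E Z_n=1$.

\begin{lemma}\label{second}
For distinct $\theta,\theta'\in\Theta$,
$$\E[\Delta(\theta)\Delta(\theta')]\le C\min\{n,|\theta-\theta'|^{-1/\zeta}\}^\alpha .$$
\end{lemma}

{\bf Proof.} Let $\delta=|\theta-\theta'|$. For a power of two $\rho\le n$, define
$G_b^\rho(n\theta)$ by using only paths whose directions stay within $\delta/3$ of $\theta$ from
time $\rho$ on. Put $\Delta^\rho(\theta)=G_1^\rho(n\theta)-G_0^\rho(n\theta)$, and define
$\Delta^\rho(\theta')$ in the same way. These variables are nonnegative and have mean one. They
are independent given $\F_\rho$, because the two cones are disjoint.

Let $M_\rho$ be the maximum of $G_1-G_0$ on $\rho\Theta'$. By Lemmas \ref{law} and \ref{slab} and
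a union bound, $\|M_\rho\|\le C\rho^a\log(2\rho)$. The restricted height is a monotone function of
the profile at time $\rho$. Raising that profile by an integer constant shifts the conditional law
of the height by the same constant. Hence
\begin{equation}\label{cond}
\E[\Delta^\rho(\theta)\mid\F_\rho]\le M_\rho,\qquad
\E[\Delta^\rho(\theta')\mid\F_\rho]\le M_\rho .
\end{equation}

Apply Lemma \ref{straight} to the environment of $G_1$. Let $r$ be the least power of two for
which that lemma applies with an error at most $\delta/3$, or let $r=n$ if that is smaller. Let
$\rho^*$ be the least power of two $\rho\ge r$ such that no $B_{\rho'}$ with $\rho\le\rho'<n$
occurs. On $\{\rho^*=\rho\}$ we have $G_1^\rho=G_1$ and $G_0^\rho\le G_0$ at both endpoints, so
$\Delta\le\Delta^\rho$ at both. If $\rho>r$, this event is contained in $B_{\rho/2}\in\F_\rho$.
Conditional independence and (\ref{cond}) now give
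$$\E[\Delta(\theta)\Delta(\theta')]\le\E\big[M_r\,\E[\Delta^r(\theta)\mid\F_r]\big]
+\sum_{\rho>r}\E[M_\rho^2;B_{\rho/2}].$$
The sum is bounded. The first term is at most
$r^\alpha\E\Delta^r(\theta)+\E[M_r^2;M_r>r^\alpha]\le Cr^\alpha$. \QED

{\it Proof of Theorem \ref{t2}.} Take $\Theta\subset\Gamma$. By Proposition \ref{gain} we may
choose $\alpha<1/2$. Then $\alpha/\zeta<2\le d-1$, so $|\theta-\theta'|^{-\alpha/\zeta}$ is
integrable over $\Theta\times\Theta$. Lemma \ref{second} gives $\E Z_n^2\le C$, and hence
$\P(Z_n>0)\ge1/C$. With at least this probability, $Z_n>0$ for infinitely many $n$. This proves
(i).

Let $A_b$ be the event that $G_b>G_{b-1}$ on an unbounded set of points with directions in
$\Theta$. Shifting the levels is ergodic, so almost surely $A_b$ occurs for infinitely many $b$.
On $A_b$, the corresponding sites $(x,G_b(x))$ lie in $C_b\setminus C_{b'}$ for every $b'<b$. By
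Lemma \ref{slab} and the Borel--Cantelli lemma, $G_b(x)/g(x)\to1$ along them, so they eventually
lie in an interior cone. This proves (ii). \QED

{\it Proof of Theorem \ref{t3}.} We saw in Section 3 that $R$ is finite. For the lower bound we may
shrink $\Theta$. By Proposition \ref{kpz} we may take any $\alpha\in(1/3,1)$. Then $\alpha>\zeta$,
and Lemma \ref{second} gives $\E Z_n^2\le Cn^{\alpha-\zeta}$. Hence
$\P(R\ge n)\ge cn^{-(3\alpha-1)/2}$. Let $\alpha$ decrease to $1/3$. \QED

\section{Proof of Proposition \ref{gain}.}

We now work in a single Poisson environment with $e=\one$. Write $X=X_\one$,
$x^\perp=x-t(x)\one$, $X_t=X(0,t\one)$ and $D(t)=-\E X_t$. Superadditivity gives $D\ge0$. Diagonal
maps of determinant one preserve the environment, so $L(x,y)$ has the law of $L(0,T\one)$ with
$T=g(y-x)/\mu\le t(y-x)$. Hence
$$N(t)=1+\sup_{s\le t}\|X_s\|$$
is a fluctuation bound, and $D\le N$. We have $N(t)=o(t)$, because $X_t/t\to0$ in probability and
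$\P(L(0,t\one)\ge k)\le t^{dk}/(k!)^d$.

For $a\in[1/3,1/2)$ and $t\ge1$, define
\begin{equation}\label{phi}
\ph(t)=\sup_{s\ge1}N(s)\min\{(t/s)^a,t/s\}.
\end{equation}
Then $\ph\ge N$, $\ph(t)/t^a$ is nondecreasing, and $\ph(t)/t$ is nonincreasing with limit zero.
So, for fixed $\eta\in(0,1]$, the pair $(\eta n,\eta^a\ph(n))$ is admissible when $n$ is large. The
constants $c,C$ below depend only on $d$, and in particular not on $a$. Thresholds for $n$ may
depend on all other parameters.

We will show that $\|X_t\|\le\ph(t)/2$ for large $t$ when $a$ is close to $1/2$. The plan of
gaining a constant factor at each scale is that of \cite{BSS2,AB}. Our gain comes from the
averaging and hypercontractivity of Benjamini, Kalai and Schramm \cite{BKS}, applied to large
blocks after a smoothing of the maximum.

Let $(s,\si)$ be admissible and fix $x_0$. There is a variable $S$ with $\E e^{cS/\si}\le C^k$ such
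that all sequences $x_0\le x_1\le\dots\le x_k$ with time steps $s$ satisfy
\begin{equation}\label{sum}
\sum_{i=1}^kX(x_{i-1},x_i)\le S-c\sum_{i=1}^k|x_i^\perp-x_{i-1}^\perp|^2/s .
\end{equation}
Indeed, apply (\ref{up}) in each slab, and sum the exponential moments over all sequences of cells.
Different slabs are independent, and half of the quadratic term makes the sum at most $C^k$. Take
$s=n/k$ and $\si=k^{-a}\ph(n)$. Then (\ref{sum}) gives $\E e^{cX_n/\si}\le C^k$, while
superadditivity gives $\E e^{-X_n/\si}\le2^k$. As $k$ is arbitrary, for every $\Lambda$ we get
\begin{equation}\label{super}
\E\exp(\Lambda|X_n|/\ph(n))\le C(\Lambda)\qquad\mbox{for large }n.
\end{equation}

The next lemma, in the spirit of \cite{Al}, says that concentration also controls the mean.

\begin{lemma}\label{mean}
For every $\eps>0$ there is $\delta>0$, independent of $a$, such that for large $n$,
$$\E|X_n-\E X_n|\le\delta\ph(n)\quad\mbox{implies}\quad\|X_n\|\le\eps\ph(n).$$
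\end{lemma}

{\bf Proof.} By (\ref{super}), $\|X_n-\E X_n\|/\ph(n)$ is as small as we wish when $\delta$ is
small. It remains to bound $D(n)$. Fix a small $\eta$, and put $h=\eta n$, $\si=\eta^a\ph(n)$ and
$\beta=c/\si$. Use the cells of the pair $(h,\si)$, and slabs of length $n-2h$.

Consider cells on the two faces of a slab, with centers at distance $j\ell$ in $V$. Let $X^*$ be
the maximum of $X(x,y)$ between them. By (\ref{ext}), $X^*\le X(u,v)+Y$, where $t(v-u)=n$,
$|v^\perp-u^\perp|=j\ell$ and $\|Y\|\le C\si$. Here $X(u,v)$ has the law of $X_T-\mu(n-T)$, and
$\mu(n-T)\ge c\eta j^2\si$ by (\ref{curv}). Superadditivity, independence and Jensen's inequality
give
$$\E e^{2\beta X_T}\le e^{2\beta D(n-T)}\,\E e^{2\beta X_n}.$$
Also $D(r)\le\mu r/2+C$, and $\E e^{2\beta X_n}\le2e^{-2\beta D(n)}$ if $\delta$ is small enough in
terms of $\eta$. By the Cauchy--Schwarz inequality,
$\E e^{\beta X^*}\le Ce^{-c\eta j^2}e^{-\beta D(n)}$. Summing over sequences of cells in $k$
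consecutive slabs, we obtain
$$e^{-\beta D(k(n-2h))}\le\E e^{\beta X_{k(n-2h)}}\le\big(C\eta^{-d}e^{-\beta D(n)}\big)^k .$$
Let $k\to\infty$ and use $D(t)=o(t)$. This gives $D(n)\le C\eta^{1/3}\log(1/\eta)\ph(n)$. \QED

\begin{lemma}\label{avg}
For all $\eta,\delta\in(0,1)$ there are $M$ and $a\in[1/3,1/2)$ with the following property. For
large $n$ there are $z_1,\dots,z_M\in V$, with $|z_i|\le\eta\sqrt{n\ph(n)}$, such that
$F=M^{-1}\sum_iX(z_i,z_i+n\one)$ satisfies $\E|F-\E F|\le\delta\ph(n)$.
\end{lemma}

{\bf Proof.} Put $\Phi=\ph(n)$ and $\ell_0=\sqrt{n\Phi}$. Place the $z_i$ on a line in $V$ at
spacing $\eta\ell_0/M$. Let $r=\eta\ell_0/(10AM)$, where $A=A(d)$ is fixed in Step 2. We will choose
$M$, a finite set ${\cal T}$, an integer $K$, the exponent $a$, and finally $n$, in this order.

\medskip
{\it Step 1: finitely many tubes.} There is a finite set ${\cal T}$ of Lipschitz maps
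$\tau:[0,1]\to V$, vanishing at $0$ and $1$ and independent of $a$ and $n$, with the following
property. For large $n$, with probability at least $1-\delta/M$, some $\tau\in{\cal T}$ satisfies
$|x^\perp-\ell_0\tau(t(x)/n)|\le r$ at all points $x$ of a geodesic from $0$ to $n\one$.

Indeed, points $x\le y$ of the geodesic satisfy $X_n=X(0,x)+X(x,y)+X(y,n\one)$. Use (\ref{up}) and
its mirror with $s=n$. If $\Lambda$ is large, then with probability at least $1-\delta/(2M)$ all
such points satisfy $|x^\perp|\le\Lambda\ell_0$ and $X(x,y)\ge-\Lambda\Phi$. Next use (\ref{up}) with
the pair $(n/J,J^{-a}\Phi)$. The number of relevant slabs and cells is polynomial in $J$. So, for
large $J$, all their variables $W$ are at most $\Phi$ with probability at least $1-\delta/(2M)$.
Then $x^\perp$ moves by at most $C\sqrt{\Lambda/J}\,\ell_0\le r/10$ within each of the $J$ slabs. We
may therefore take for ${\cal T}$ the piecewise linear maps whose values at the times $i/J$ lie in a
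suitable finite grid.

\medskip
{\it Step 2: localization and truncation.} Cut $[0,n]$ into $K$ slabs of length $s=n/K$, and put
$$\si=K^{-a}\Phi,\qquad\ell=\sqrt{s\si}=K^{-(1+a)/2}\ell_0,\qquad U=K^{1/10}\si .$$
All requirements on $K$ below are uniform in $a$. Let $x,y$ lie on the two faces of a slab, with
$|x^\perp-y^\perp|\le3r$. For large $n$ this implies $x\le y$. Let $\hat L(x,y)$ be the length of the
longest chain between them that uses only points $q$ with $|q^\perp-x^\perp|\le Ar$. Let
$\kappa(x,y)$ be $\hat L(x,y)-g(y-x)$ truncated to $[-U,U]$, and put
$$\hat X(x,y)=g(y-x)-\mu s+\kappa(x,y).$$

Call a cell $Q$ {\em regular} in slab $i$ if $W\le U/2$ for all cells within distance $2Ar$ of $Q$ in
that slab. For large $K$ this fails with probability at most $\exp(-cK^{1/10})$. If $x$ is over a
regular cell, then $\hat X(x,y)=X(x,y)$. Indeed, (\ref{both}) gives $|L(x,y)-g(y-x)|\le U$, and hence
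$X(x,y)\ge-U-Cr^2/s$. If a geodesic moved a distance $Ar$ from $x^\perp$, then two applications of
(\ref{up}) would give $X(x,y)\le U-cA^2r^2/s$. Since $U\le r^2/s$ for large $K$, this is impossible
once $A=A(d)$ is large.

Let $\hat W_{i,Q}$ be the least nonnegative number such that, in slab $i$ and for $x$ over $Q$,
\begin{equation}\label{hat}
|\kappa(x,y)|\le\hat W_{i,Q}+\si\log^2(2+|x^\perp-y^\perp|/\ell).
\end{equation}
It is at most $W$ if $Q$ is regular, and at most $U$ in any case. So $\|\hat W_{i,Q}\|\le C\si$.

\medskip
{\it Step 3: smoothing the maximum.} A {\em tube} is a pair $\pi=(z,\tau)$, where $z$ is one of the
$z_i$ and $\tau\in{\cal T}$. Let $X_\pi$ be the maximum of $\sum_{i=1}^K\hat X(x_{i-1},x_i)$ over all
sequences with
$$x_0=z,\qquad x_K=z+n\one,\qquad t(x_i)=is,\qquad|x_i^\perp-z-\ell_0\tau(i/K)|\le r.$$
With $\beta=\log(1+|{\cal T}|)/(\delta\Phi)$, define
$$f=\frac1{M\beta}\sum_z\log\sum_\tau e^{\beta X_{z,\tau}},\qquad
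w_{z,\tau}=\frac{e^{\beta X_{z,\tau}}}{M\sum_{\tau'}e^{\beta X_{z,\tau'}}}.$$
By Steps 1 and 2, with probability at least $1-2\delta$ we have
$\max_\tau X_{z,\tau}=X(z,z+n\one)$ for every $z$. Hence
\begin{equation}\label{close}
\P(|f-F|>\delta\Phi)\le2\delta .
\end{equation}

Divide each slab into {\em blocks} by tiling $V$ with cubes of diameter $r$. For a block $B$ of slab
$i$, write $B\in\pi$ if its cube is within distance $(A+1)r$ of $z+\ell_0\tau((i-1)/K)$. Then $X_\pi$
depends only on the blocks $B\in\pi$, and there are at most $C$ of them in each slab. Put
$w_B=\sum_{\pi\ni B}w_\pi\le1$. For fixed $\tau$, at most one $z$ has $B\in(z,\tau)$, and
$\E w_{z,\tau}$ does not depend on $z$. Therefore
\begin{equation}\label{wB}
\E w_B\le1/M,\qquad\sum_Bw_B\le CK.
\end{equation}

A superscript $B$ means that the block $B$ has been resampled, and $\E'$ denotes expectation over
the new sample. Resampling changes each $X_\pi$ by at most $2U$, and $\beta U\to0$ as $K\to\infty$.
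So, for large $K$, it changes each $w_\pi$ by a factor of at most two. The mean value theorem then
gives $|f-f^B|\le2\sum_{\pi\ni B}w_\pi|X_\pi-X_\pi^B|$. Put
$$\nabla_Bf=f-\E'f^B,\qquad q_B=\sum_\pi w_\pi\,\E'(X_\pi-X_\pi^B)^4 .$$
By H\"older's inequality,
\begin{equation}\label{grad}
|\nabla_Bf|\le2w_B^{3/4}q_B^{1/4}.
\end{equation}

\medskip
{\it Step 4: the total influence.} We claim that, for large $K$,
\begin{equation}\label{four}
\sum_B\E q_B\le CK\si^4,
\end{equation}
where $C$ does not depend on $M$ or ${\cal T}$. Exchange the old and new samples of $B$ and use
$w_\pi\le2w_\pi^B$. This gives $\E q_B\le3\E\sum_\pi w_\pi\E'(X_\pi-X_\pi^B)_+^4$.

Fix $\pi$ and an optimal sequence $(x_i)$ for it. Let $x_{i-1}$ be over the cell $Q_i$, and put
$\Delta_i=|x_i^\perp-x_{i-1}^\perp|/\ell$. Define $Y_{i,Q}\ge0$ by
$$\si^4Y_{i,Q}^4=\hat W_{i,Q}^4+\sum_B\E'(\hat W_{i,Q}^B)^4,$$
where the sum is over the blocks of slab $i$ within distance $(A+2)r$ of $Q$. Then
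$\|Y_{i,Q}\|\le C$, and $Y_{i,Q}$ depends only on slab $i$. Using the same sequence $(x_i)$ after
resampling, we get from (\ref{hat}) that
\begin{equation}\label{path}
\sum_B\E'(X_\pi-X_\pi^B)_+^4\le C\si^4\sum_{i=1}^K(Y_{i,Q_i}^4+1+\Delta_i^2).
\end{equation}

We bound the two random sums on the right. For large $K$, the center line of the tube moves by at
most $\ell$ in each slab. Following it, and using (\ref{hat}) and the independence of the slabs, we
get $X_\pi\ge-CK\si$ except with probability $e^{-K}$. If all cells meeting the tube are regular,
then (\ref{sum}) gives $X_\pi\le S-c\si\sum_i\Delta_i^2$. Thus $\sum_i\Delta_i^2\le CK$, and hence
$\sum_i\Delta_i\le CK$, except with probability $K^{-2}$.

For $\sum_iY_{i,Q_i}^4$ we argue as for greedy lattice animals \cite{CGGK}. Except with probability
$K^{-2}$, all $Y_{i,Q}$ within distance $CK\ell$ of $z$ are at most $\log^2K$. Let $y\le\log^2K$ be a
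power of two, and put $m=y^5$. Group the slabs into runs of $m$, and record $x_i^\perp$ at the start
of each run, rounded to a grid of mesh $m^2\ell$. Since $\sum_i\Delta_i\le CK$, there are at most
$e^{CK/m}$ possible records. The sequence moves more than $m^2\ell$ in at most $CK/m^2$ runs, which
contain at most $CK/m$ slabs. For a fixed record, consider for each $i$ the event that
$Y_{i,Q}\ge y$ for some $Q$ within distance $Cm^2\ell$ of the recorded point. These events are
independent, and each has probability at most $Cm^{2d}e^{-cy}\le C/m$. By Chernoff's bound and a
union bound over records,
$$\#\{i:Y_{i,Q_i}\ge y\}\le CK/y^5$$
except with probability $e^{-K/m}$. Summing over $y$ gives $\sum_iY_{i,Q_i}^4\le CK$.

So, for large $K$, with probability at least $1-1/K$ the right side of (\ref{path}) is at most
$CK\si^4$ for all $M|{\cal T}|$ tubes. The left side is always at most $CKU^4=CK^{7/5}\si^4$. Since
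$\sum_\pi w_\pi=1$, this proves (\ref{four}).

\medskip
{\it Step 5: hypercontractivity.} Let $(P_u)_{u\ge0}$ be the semigroup that resamples each block at
rate one. Suppose a function $h>0$ changes by a factor of at most two when one block is changed.
With all other blocks fixed, $\Ent(h^2)\le\Var(h^2)/\E h^2\le16\Var(h)$. Tensorization of entropy and
Jensen's inequality give
$$\E h^2\,\log\frac{\E h^2}{(\E h)^2}\le\Ent(h^2)\le16\sum_B\E(\nabla_Bh)^2 .$$
This applies to $h=P_uw_B$ for every block $B$ that belongs to a tube. For this $h$, the last sum
equals $-\frac12\frac{d}{du}\E h^2$. Thus $\gamma(u)=\log(\E h^2/(\E h)^2)$ satisfies
$\gamma'\le-\gamma/8$ and $\gamma(0)\le\log(1/\E w_B)$. With (\ref{wB}) we get, for $0\le u\le1$,
$$\sum_B\E(P_uw_B)^2\le\sum_B(\E w_B)^{2-e^{-u/8}}\le CKM^{-u/10}.$$
By (\ref{grad}) and H\"older's inequality, $(P_u\nabla_Bf)^2\le4(P_uw_B)(P_uq_B)^{1/2}$. The
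Cauchy--Schwarz inequality and (\ref{four}) then give
$$\sum_B\E(P_u\nabla_Bf)^2\le CK\si^2M^{-u/20}.$$
In terms of the Efron--Stein decomposition $f=\sum_{\cal S}f_{\cal S}$ over sets of blocks, the left
side equals $\sum_{\cal S}|{\cal S}|e^{-2u|{\cal S}|}\E f_{\cal S}^2$. Its integral over $[0,1]$ is at
least $\frac13\Var f$. Therefore
$$\Var f\le CK^{1-2a}\Phi^2/\log M .$$

Choose $M$ with $2C/\log M\le\delta^3$, then ${\cal T}$ and $K$, and then $a$ with $K^{1-2a}\le2$. By
Chebyshev's inequality and (\ref{close}), $F$ is within $2\delta\Phi$ of a constant with probability
at least $1-3\delta$. Since $\|F\|\le\Phi$, this gives $\E|F-\E F|\le C\sqrt\delta\,\Phi$. As $\delta$
was arbitrary, the lemma follows. \QED

{\it Proof of Proposition \ref{gain}.} Let $\eps=10^{-3}$, and take $\delta$ from Lemma \ref{mean}.
Let $H$ be a large multiple of $1/\eps$. Fix $a$ by applying Lemma \ref{avg} with $\eta=H^{-2/3}/2$
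and with $\delta/4$ in place of $\delta$.

For large $t$, put $h=t/H$, $\si=H^{-1/3}\ph(t)$, and $n_i=t+2ih$ for $|i|\le\eps H$. Let $F_i$ be the
average in Lemma \ref{avg} for the length $n_{i-1}$, translated by $h\one$. The pair $(h,\si)$ is
admissible, and the shifts $z$ have length at most $\sqrt{h\si}$. Superadditivity and Lemma
\ref{slab} (i) give $X_{n_i}\ge F_i-Y_i$ with $Y_i\ge0$ and $\E Y_i\le C\si$. Hence
$$\E|X_{n_i}-F_i|\le D(n_{i-1})-D(n_i)+C\si .$$
Sum this over $1\le i\le\eps H$, and separately over $-\eps H<i\le0$. The sums telescope, so each
range contains an $i$ with
$$\E|X_{n_i}-F_i|\le\big((\eps H)^{-1}+CH^{-1/3}\big)\ph(t)\le\delta\ph(t)/8,$$
provided $H$ was chosen large. For such an $i$, $\E|X_{n_i}-\E X_{n_i}|\le\delta\ph(n_i)$. By Lemma
\ref{mean}, we have found $n^-\le t\le n^+$, both within $2\eps t$ of $t$, with
$\|X_{n^\pm}\|\le\eps\ph(n^\pm)$. Now
$$X_{n^-}+X(n^-\one,t\one)\le X_t\le X_{n^+}-X(t\one,n^+\one),$$
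and so
$$\|X_t\|\le3\eps\ph(t)+2N(2\eps t)\le\big(3\eps+2(2\eps)^{1/3}\big)\ph(t)\le\ph(t)/2 .$$

It follows that $N(s)\le C'+\ph(s)/2$ for all $s\ge1$, for some finite $C'$. Substitute this in
(\ref{phi}), and note that $\ph(s)\min\{(t/s)^a,t/s\}\le\ph(t)$. We get $\ph(t)\le C't^a+\ph(t)/2$.
Since $\ph(t)$ is finite, $N(t)\le\ph(t)\le2C't^a$. \QED

\begin{thebibliography}{99}
\bibitem{AKN} M. Aizenman, H. Kesten and C. M. Newman, Uniqueness of the infinite cluster and
continuity of connectivity functions for short and long range percolation, {\it Comm. Math. Phys.}
{\bf 111} (1987).
\bibitem{Al} K. S. Alexander, Approximation of subadditive functions and convergence rates in
limiting-shape results, {\it Ann. Probab.} {\bf 25} (1997).
\bibitem{AB} S. Armstrong and A. Bou-Rabee, Fluctuation bounds for rotationally invariant
first-passage percolation, arXiv:2610.42124.
\bibitem{BDJ} J. Baik, P. Deift and K. Johansson, On the distribution of the length of the longest
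increasing subsequence of random permutations, {\it J. Amer. Math. Soc.} {\bf 12} (1999).
\bibitem{BDMMZ} J. Baik, P. Deift, K. McLaughlin, P. Miller and X. Zhou, Optimal tail estimates for
directed last passage site percolation with geometric random variables, {\it Adv. Theor. Math.
Phys.} {\bf 5} (2001).
\bibitem{BHS} R. Basu, C. Hoffman and A. Sly, Nonexistence of bigeodesics in planar exponential last
passage percolation, {\it Comm. Math. Phys.} {\bf 389} (2022).
\bibitem{BSS1} R. Basu, V. Sidoravicius and A. Sly, Last passage percolation with a defect line and
the solution of the slow bond problem, arXiv:1408.3464.
\bibitem{BSS2} R. Basu, V. Sidoravicius and A. Sly, Rotationally invariant first passage
percolation: breaking the $n/\log n$ variance barrier, arXiv:2604.01214.
\bibitem{BKS} I. Benjamini, G. Kalai and O. Schramm, First passage percolation has sublinear distance
variance, {\it Ann. Probab.} {\bf 31} (2003).
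\bibitem{vdB} J. van den Berg, A note on disjoint-occurrence inequalities for marked Poisson point
processes, {\it J. Appl. Probab.} {\bf 33} (1996).
\bibitem{BK} J. van den Berg and H. Kesten, Inequalities with applications to percolation and
reliability, {\it J. Appl. Probab.} {\bf 22} (1985).
\bibitem{BB} B. Bollob\'as and G. Brightwell, The height of a random partial order: concentration of
measure, {\it Ann. Appl. Probab.} {\bf 2} (1992).
\bibitem{BW} B. Bollob\'as and P. Winkler, The longest chain among random points in Euclidean space,
{\it Proc. Amer. Math. Soc.} {\bf 103} (1988).
\bibitem{CGGK} J. T. Cox, A. Gandolfi, P. S. Griffin and H. Kesten, Greedy lattice animals I: upper
bounds, {\it Ann. Appl. Probab.} {\bf 3} (1993).
\bibitem{DNV} D. Dauvergne, M. Nica and B. Vir\'ag, Uniform convergence to the Airy line ensemble,
arXiv:1907.10160.
\bibitem{DZ} D. Dauvergne and L. Zhang, Characterization of the directed landscape from the KPZ fixed
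point, arXiv:2412.13032.
\bibitem{DK} E. Domany and W. Kinzel, Directed percolation in two dimensions: numerical analysis and
an exact solution, {\it Phys. Rev. Lett.} {\bf 47} (1981).
\bibitem{GH} G. Grimmett and P. Hiemer, Directed percolation and random walk, arXiv:math/0108062.
\bibitem{J} K. Johansson, Shape fluctuations and random matrices, {\it Comm. Math. Phys.} {\bf 209}
(2000).
\bibitem{N} C. M. Newman, A surface view of first-passage percolation, {\it Proceedings of the
International Congress of Mathematicians (Z\"urich, 1994)}, Birkh\"auser, 1995.
\bibitem{RD} R. Rajesh and D. Dhar, An exactly solvable anisotropic directed percolation model in
three dimensions, {\it Phys. Rev. Lett.} {\bf 81} (1998).
\bibitem{SS} A. Sarkar and R. Sun, Brownian web in the scaling limit of supercritical oriented
percolation in dimension $1+1$, {\it Electron. J. Probab.} {\bf 18} (2013).
\bibitem{Se} T. Sepp\"al\"ainen, Large deviations for increasing sequences on the plane, {\it Probab.
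Theory Related Fields} {\bf 112} (1998).
\bibitem{Sw} J. M. Swart, The contact process seen from a typical infected site, {\it J. Theoret.
Probab.} {\bf 22} (2009).
\bibitem{WZ} X.-Y. Wu and Y. Zhang, A geometrical structure for an infinite oriented cluster and its
uniqueness, {\it Ann. Probab.} {\bf 36} (2008).
\end{thebibliography}

\end{document}
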